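\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\one}{\mathbf 1}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\VV}{\mathcal V}
\newcommand{\KMW}{\mathbf K^{MW}}
\newcommand{\KM}{\mathbf K^{M}}
\newcommand{\CW}{\widetilde{CH}{}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Pic}{Pic}

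\title{Murthy's splitting problem beyond corank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a smooth affine algebra of dimension $d$ over an algebraically closed field. Murthy's splitting conjecture, a theorem in characteristic zero, says that a projective $R$-module of rank $d-1$ splits off a free summand of rank one if its top Chern class vanishes. We treat the lower ranks. In characteristic zero we prove that a module of rank $d-2$ splits if and only if its Chow--Witt Euler class vanishes. For every rank $r$ with $d/2<r<d$ we define an obstruction class from the first $d-r$ slices of the sphere spectrum, and prove that its vanishing is equivalent to splitting. Explicit examples show, for each rank $r\geq2$, that the top Chern class fails to detect splitting in dimension $r+2$, and that the Euler class fails in dimension $r+3$. This determines the exact range of both criteria.
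\end{abstract}

\maketitle

\section{Introduction}
Let $k$ be an algebraically closed field, $X=\Spec(R)$ a smooth affine variety of dimension $d$ over $k$, and $P$ a projective $R$-module of rank $r\geq1$. We say that $P$ \emph{splits} if $P\simeq P'\oplus R$ for some $P'$, and we call $d-r$ the \emph{corank} of $P$. The splitting problem asks for the precise obstruction to such a decomposition. Our results on it fall into three parts.

\medskip
\noindent{\bf 1. The splitting problem in corank two:}
By Serre's theorem $P$ splits if $r>d$. For $r=d$, Murthy \cite{mu1} proved that $P$ splits if and only if $c_r(P)=0$ in $CH^r(X)$, and in \cite{mu2} he asked whether the same holds for $r=d-1$. Asok--Fasel \cite{af1,af2} proved this for $d=3,4$ in characteristic different from $2$. Over $\overline{\mathbb F}_p$ ($p\neq2$), Das \cite{das} constructed an obstruction in corank one for modules with trivial determinant, and deduced that such a module splits if and only if it maps onto a complete intersection ideal of height $d-1$. Asok--Bachmann--Hopkins then obtained the following theorem.

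\begin{theorem}\cite{abh}\label{murthy}
Let $\operatorname{char}k=0$ and $r=d-1$. Then $P$ splits if and only if $c_r(P)=0$.
\end{theorem}

\begin{question}\label{question}
What is the precise obstruction when $r\leq d-2$?
\end{question}

Barge--Morel \cite{bm} refined $c_r(P)$ to the \emph{Euler class} $e(P)$ in the Chow--Witt group $\CW^r(X,\det P^\vee)$. In corank two, Morel's obstruction theory \cite{mo} produces two further obstructions after $e(P)$. Liu--Yang \cite{ly} have splitting statements in this corank which are conditional on cohomological hypotheses. We show that no hypothesis is needed (see (\ref{coranktwo}) below).

\begin{theorem}\label{A}
Let $\operatorname{char}k=0$, $d\geq3$ and $r=d-2$. Then $P$ splits if and only if $e(P)=0$ in $\CW^{d-2}(X,\det P^\vee)$.
\end{theorem}

\medskip
\noindent{\bf 2. An obstruction in higher corank:}
For each $c\geq1$ we define a group $\Ob_c(P)$ and a class $e_c(P)$ in it. The first of these are $CH^r(X)$ and $c_r(P)$. In general $\Ob_c(P)$ is assembled from $CH^r(X)$ and finitely many motivic cohomology groups of $X$ with finite coefficients, of weights $r+1,\dots,r+c-1$. The next theorem answers (\ref{question}) for all ranks above half the dimension (see (\ref{split})). Its case $c=1$ is (\ref{murthy}).

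\begin{theorem}\label{B}
Let $\operatorname{char}k=0$, $2r>d$ and $c=d-r\geq1$. Then $P$ splits if and only if $e_c(P)=0$ in $\Ob_c(P)$.
\end{theorem}

Das \cite{das} raised the problem of comparing his $(d-1)$\textsuperscript{th} Euler class group with $CH^{d-1}(X)$. For the Euler class groups of Bhatwadekar--Sridharan \cite{bs}, in characteristic zero, our method gives $E^{d-1}(R)\simeq CH^{d-1}(X)$ for $d\geq5$ and $E^{d-2}(R)\simeq\CW^{d-2}(X)$ for $d\geq7$ (see (\ref{ecg})).

\medskip
\noindent{\bf 3. The exact range of the two criteria:}
Mohan Kumar \cite{mk} found a non-free stably free module of rank two on a smooth affine fourfold, so the Chern class criterion fails for $(r,d)=(2,4)$. This leaves open whether it holds in corank two when the rank is large. It does not (see (\ref{lines}), (\ref{stablyfree})).

\begin{theorem}\label{C}
Let $k$ be any algebraically closed field and let $r\geq2$. There are a smooth affine $k$-variety of dimension $r+2$ and a projective module $P$ of rank $r$ on it, with trivial determinant, such that $c_r(P)=0$ and $P$ does not split. If $r$ is even, $P$ can be chosen to be stably free and to map onto a complete intersection ideal of height $r$.
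\end{theorem}

Thus the criterion of Das does not extend to corank two either. We also show that $e_c$ cannot be replaced by $e_{c-1}$ in (\ref{B}) when $c$ is prime, and that (\ref{A}) fails in corank three. The outcome is as follows.

\begin{corollary}\label{D}
Let $\operatorname{char}k=0$ and fix $d\geq r\geq2$. Consider all projective modules $P$ of rank $r$ on all smooth affine $k$-varieties of dimension $d$.
\begin{enumerate}
\item The condition $c_r(P)=0$ always implies that $P$ splits if and only if $d\leq r+1$.
\item The condition $e(P)=0$ always implies that $P$ splits if and only if $d\leq r+2$.
\end{enumerate}
\end{corollary}

The usual approach to these problems goes through the homotopy sheaves of $\A^r\setminus0$ one at a time. We filter the obstruction by weight instead. In weights at least $d$, torsion motivic cohomology of $X$ is \'etale cohomology, and this vanishes above degree $d$ because $X$ is affine. The idea of applying Suslin's comparison theorem along the slice tower is due to Levine \cite{l2}, who used it for a point; see also \cite{beo}. The passage from stable to unstable obstructions rests on the Freudenthal theorem of \cite{abh}. We use these tools in characteristic zero, and we do not prove (\ref{A}) or (\ref{B}) in positive characteristic. The examples are elementary. They combine Mohan Kumar's use of forms over $k(t)$ with a divisibility property of Euler characteristics of the kind found by Esnault--Levine--Wittenberg \cite{elw}.

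\section{Some preliminary results}\label{prelim}
In Sections \ref{prelim}--\ref{two} the field $k$ is algebraically closed of characteristic zero. Sheaves are taken in the Nisnevich topology, and spaces are replaced by their motivic localizations.

We write $\one$ for the sphere spectrum in $SH(k)$ and $\Sigma^{a,b}=S^{a-b}\wedge\Gm^{\wedge b}\wedge(-)$. For a spectrum $W$, the sheaf $\pi_j(W)_n$ is associated to $U\mapsto[\Sigma^jU_+,\Sigma^{n,n}W]$. We call $W$ \emph{torsion} if $W\otimes\Q=0$. Let $\CC(a,b)$ be the smallest class of spectra which is closed under colimits and extensions and contains $\Sigma^{a,b}V_+$ for all smooth $V$. It is stable under $\Sigma^{1,0}$ and $\Sigma^{1,1}$. The Thom spectrum of a virtual bundle $\xi$ is denoted by $\Th(\xi)\in SH(k)$.

We use the following facts from Morel's book \cite{mo}. Abelian homotopy sheaves are strictly $\A^1$-invariant. Such sheaves form an abelian category, on which the contraction $M\mapsto M_{-1}$ is exact. Moreover:
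\begin{enumerate}
\item[(M1)] For $n\geq1$, homomorphisms $\KMW_n\to M$ over a smooth scheme $U$ correspond to elements of $M_{-n}(U)$. Since $-1$ is a square, the $m$-th power map of $\Gm$ acts on $M_{-1}$ as multiplication by $m$.
\item[(M2)] At a point $x$ of codimension $n$, the local cohomology $H^i_x(X,M)$ is zero for $i\neq n$ and is isomorphic to $M_{-n}(k(x))$ for $i=n$.
\item[(M3)] For $r\geq2$, stabilization identifies $\pi_{r-1}(\A^r\setminus0)$ with $\pi_0(\one)_r=\KMW_r$. The kernel $\mathbf I^{n+1}$ of $\KMW_n\to\KM_n$ is killed by $2$ and vanishes on smooth $k$-schemes of dimension at most $n$.
\end{enumerate}
If $\Gm$ acts on $M$ and $L$ is a line bundle on $X$, we write $M(L)$ for the twisted sheaf on the small site $X_\Nis$. Any action of $GL_r$ on $M$ factors through the determinant, because elementary matrices act trivially by $\A^1$-invariance. By (M2), $H^n(X,M(L))=0$ if $M_{-n}=0$.

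Let $f_j$ and $s_j$ be Voevodsky's effective covers and slices.

\begin{theorem}\label{slices}
\begin{enumerate}
\item \cite{l2}, \cite[2.12]{rso} We have $s_0\one=H\Z$, $s_1\one=\Sigma^{1,1}H\Z/2$, and for $j\geq1$
\[
s_j\one=\bigoplus_{i=1}^j\Sigma^{2j-i,j}HA_{i,j},\qquad A_{i,j}=\operatorname{Ext}^{i,2j}_{MU_*MU}(MU_*,MU_*).
\]
The group $A_{i,j}$ is finite, and its order is prime to every prime $\ell>j+1$.
\item \cite[16.2]{cd}, \cite[Proposition 4]{ba} We have $\one\otimes\Q=H\Q$, and $f_j\one\in\CC(j,j)$. In particular $f_j\one$ is torsion for $j\geq1$.
\item \cite[Theorem 4]{l1} Let $W$ be compact. Given $i,j,d$, the map $\pi_i(f_nW)_0\to\pi_i(f_jW)_0$ is zero on smooth schemes of dimension at most $d$ for all large $n$.
\end{enumerate}
\end{theorem}

\begin{theorem}\cite{su}\label{suslin}
If $V$ is smooth and quasi-projective and $b\geq\dim V$, then $H^{a,b}(V,\Z/m)\simeq H^a_{\text{\rm\'et}}(V,\mu_m^{\otimes b})$ for all $a$.
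\end{theorem}

Put $Q=\Omega^\infty\Sigma^\infty$, with stabilization with respect to $\PP^1$. Weakly $S^{p,q}$-cellular spaces are defined in \cite{abh}. We only need to know that $S^{p,q}$ is one, and that every such space is $(p-q-1)$-connected and has its suspension spectrum in $\CC(p,q)$.

\begin{theorem}\cite[Section 6]{abh}\label{freud}
Let $Z$ be weakly $S^{p,q}$-cellular, with $p-q\geq2$ and $q\geq2$. Then the fibre of $Z\to QZ$ is weakly $S^{a,2q}$-cellular, where $a=\min(2p-1,p+2q-1)$.
\end{theorem}

\begin{theorem}\cite[Section 5]{afh}\label{rational}
For $r\geq2$, the map $\A^r\setminus0\to K(\Z(r),2r-1)$ induces isomorphisms on homotopy sheaves tensored with $\Q$.
\end{theorem}

\begin{corollary}\label{fibre}
Let $Y=\A^r\setminus0\simeq S^{2r-1,r}$ and let $F$ be the fibre of $Y\to QY$.
\begin{enumerate}
\item If $r\geq2$ and $n>r$, then $(\pi_jY)_{-n}$ is torsion for all $j\geq1$.
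\item If $r\geq3$, then $F$ is $(2r-4)$-connected and its homotopy sheaves are torsion. The spectrum $\Sigma^\infty F$ is torsion and lies in $\CC(4r-3,2r)$, and $\pi_{2r-3}F=\pi_{2r-3}(\Sigma^\infty F)_0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Motivic cohomology vanishes in negative weights, so (1) follows from (\ref{rational}). By (\ref{rational}) and (\ref{slices})(2), the sheaves $\pi_jF$ are torsion. By (\ref{freud}), $F$ is weakly $S^{4r-3,2r}$-cellular. Its stalks are thus simply connected and rationally acyclic, so $\Sigma^\infty F$ is torsion. Applying (\ref{freud}) to $F$, we see that the fibre of $F\to QF$ is $(4r-8)$-connected, and $4r-8\geq2r-3$.
\end{proof}

\section{Two vanishing theorems}

\begin{theorem}\label{vanish}
Let $X$ be smooth and affine of dimension $d$, and let $\xi$ be a virtual bundle of rank zero on $X$. Let $W\in\CC(a,b)$ be torsion, where $a>d$ and $b\geq d$. Then $[\Th(\xi),W]=0$.
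\end{theorem}

\begin{proof}
Let $\VV$ be the class of spectra $W$ with $[\Th(\xi),\Sigma^iW]=0$ for all $i\geq0$. It is closed under extensions and cofibres, and under sums since $\Th(\xi)$ is compact. Hence it is closed under colimits.

\smallskip
\noindent\emph{Step 1. If $W\in\CC(a,b)$ and $m\geq1$, then $H\Z\wedge W/m\in\VV$.}
We may assume that $W=\Sigma^{a,b}V_+$ with $V$ smooth and affine. Choose a smooth projective compactification of $V$ with strict normal crossing boundary, and remove the boundary components one at a time. The Gysin triangles show that $H\Z\wedge V_+$ is an iterated extension of spectra $H\Z\wedge\Sigma^{n,n}V'_+$, where $n\geq0$ and $V'$ is smooth, projective and connected. Let $v=\dim V'$. By the Thom isomorphism and duality for $V'$,
\[
[\Th(\xi),\,H\Z/m\wedge\Sigma^{a+n+i,b+n}V'_+]=H^{a+n+i+2v,\;b+n+v}(X\times V',\Z/m).
\]
The weight is at least $\dim(X\times V')$, so this is an \'etale cohomology group by (\ref{suslin}). As $X$ is affine, the \'etale cohomology of $X\times V'$ vanishes above degree $d+2v$. Since $a>d$, the group is zero.

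\smallskip
\noindent\emph{Step 2. The spectrum $W=\Sigma^{a,b}V_+/m$ lies in $\VV$ for every smooth $V$.}
We are free to increase $a$, so it suffices to show that every map $\varphi:\Th(\xi)\to W$ is zero. By (\ref{slices})(1), $W\wedge s_j\one$ is obtained by sums and cofibres from the spectra $H\Z\wedge\Sigma^{2j-i,j}W$ with $i\leq j$. It therefore lies in $\VV$ by Step 1. Hence $\varphi$ lifts to $W\wedge f_n\one$ for every $n$. This spectrum is $n$-effective, so $\varphi$ factors through $f_nW$.

The descent spectral sequence on $X_\Nis$ gives $[\Th(\xi),f_jW]$ a filtration, natural in $j$, with $d+1$ graded pieces. The $i$-th piece is a subquotient of the $i$-th cohomology of a twist of $\pi_i(f_jW)_0$. By (\ref{slices})(3), for each $j$ the map $[\Th(\xi),f_nW]\to[\Th(\xi),f_jW]$ is zero on all graded pieces once $n$ is large. A composite of $d+1$ such maps is zero. As $W=f_0W$, we get $\varphi=0$.

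\smallskip
\noindent\emph{Step 3. The general case.}
Let $W\in\CC(a,b)$ be torsion. The small object argument gives a cofibre sequence $W'\to W\to W''$ in which $W'$ is built by colimits and extensions from the spectra of Step 2, and
\[
[\Sigma^{a+i,b}V_+/m,\,W'']=0\qquad\text{for all $V$, $m\geq 1$ and $i\geq0$.}
\]
The spectrum $W''$ is torsion. So any map $\Sigma^{a+i,b}V_+\to W''$ is killed by some $m$, extends to $\Sigma^{a+i,b}V_+/m$, and is zero. It follows that there is no non-zero map from an object of $\CC(a,b)$ to $W''$. But $W''\in\CC(a,b)$. Thus $W''=0$ and $W=W'\in\VV$.
\end{proof}

The second result uses the divisibility of the Picard group of an affine curve, as in Murthy's work \cite{mu1}.

\begin{proposition}\label{top}
Let $X$ be smooth and affine of dimension $d\geq2$. Let $M$ be a strictly $\A^1$-invariant sheaf with an action of $\Gm$, such that $M_{-d}(k)$ and $M_{-d-1}(k)$ are torsion. Then $H^d(X,M(L))=0$ for every line bundle $L$.
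\end{proposition}

\begin{proof}
By (M2) the group is generated by classes supported at closed points $x$. Trivialize $L$ near $x$. Such a class is then given by an element $a\in M_{-d}(k)$. It lies in the image of the map induced on $H^d_x$ by the homomorphism $\alpha:\KMW_d\to M$ which corresponds to $a$.

Let $u$ be the coordinate of $\Gm$. The element $u\cdot a-a\in M_{-d}(\Gm)$ vanishes at $u=1$, so it lies in $M_{-d-1}(k)$. Choose $m\geq1$ killing both this element and $a$. By (M1) we have $m\alpha=0$ and $u^m\cdot a=a$. Thus $\alpha$ is fixed by the $m$-th power of any unit. Every unit of $\OO_{X,x}^h$ is an $m$-th power, so the choice of trivialization above does not matter.

Choose a smooth closed irreducible curve $C\subset X$ through $x$. As $C$ is affine, $\Pic(C)$ is divisible, and $L|_C$ is an $m$-th power. The henselization of $X$ along $C$ has the same Picard group as $C$. Hence $L$ is an $m$-th power on an \'etale neighbourhood $U$ of $C$, and $\alpha$ defines a map $\KMW_d\to M(L)$ on $U_\Nis$. The image of
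\[
H^d_C(U,\KMW_d)\longrightarrow H^d_C(U,M(L))=H^d_C(X,M(L))
\]
contains our class and is killed by $m$. By purity the source is $H^1(C,\KMW_1(\det N))$, where $N$ is the normal bundle. This is $\Pic(C)$ by (M3). It is divisible, so the image is zero.
\end{proof}

\section{The obstruction classes}
Let $E\to X$ be the vector bundle whose module of sections is $P$, and put $L=\det P$.

\begin{definition}
Let $\pi(P)=[\Th(-E),\one]$. This is the group of maps in $SH(X)$ from the unit to the fibrewise Thom space $\Th_X(E)$. The zero section defines the \emph{stable Euler class} $e^\st(P)\in\pi(P)$; see \cite{djk,bw}. For $c\geq1$ we put
\[
\Ob_c(P)=[\Th(-E),\one/f_c\one],
\]
and we let $e_c(P)\in\Ob_c(P)$ be the image of $e^\st(P)$.
\end{definition}

All these classes vanish if $P$ splits. By (\ref{slices})(1) and the Thom isomorphism, $\Ob_1(P)=CH^r(X)$ and $e_1(P)=c_r(P)$, and there are exact sequences
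\begin{equation}\label{steps}
\bigoplus_{i=1}^jH^{2r+2j-i,\;r+j}(X,A_{i,j})\longrightarrow\Ob_{j+1}(P)\longrightarrow\Ob_j(P).
\end{equation}

\begin{proposition}\label{truncate}
If $c\geq\max(1,d-r)$, then $\pi(P)\to\Ob_c(P)$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $\xi=\OO^r-E$ and $W=\Sigma^{2r,r}f_c\one$. There is an exact sequence
\[
[\Th(\xi),W]\to\pi(P)\to\Ob_c(P)\to[\Th(\xi),\Sigma W].
\]
By (\ref{slices})(2), $W$ is torsion and lies in $\CC(2r+c,r+c)$. As $r+c\geq d$ and $2r+c>d$, the outer groups vanish by (\ref{vanish}).
\end{proof}

We now compare $e^\st(P)$ with the unstable problem, by the fibrewise construction familiar from topology. Let $S$ be $E\setminus0$, regarded as a motivic space over $X$. The space $\Th_X(E)$ is the unreduced suspension of $S$, its two vertices being the zero section and the base point. Let $S^\st$ be the space of paths between these two points in $Q\Th_X(E)$, formed over $X$. There is a natural map $S\to S^\st$, and $S^\st$ has a section if and only if $e^\st(P)=0$.

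This construction is functorial in $E$ and commutes with smooth base change. So $S\to S^\st$ is the twist, by the frame bundle of $E$, of a $GL_r$-equivariant map $Y\to Y^\st$, where $Y=\A^r\setminus0$. A base point of $Y$ identifies the latter map with $Y\to\Omega Q\Sigma Y=QY$.

\begin{lemma}\label{section}
If $S$ has a section, then $P$ splits.
\end{lemma}

\begin{proof}
A section gives a right inverse of $E\setminus0\to X$ in the motivic homotopy category over $k$. The pull-back of $E$ to $E\setminus0$ has a nowhere vanishing section, so its classifying map factors through $BGL_{r-1}$. The same is then true for $E$. On smooth affine schemes, $BGL_n$ represents vector bundles of rank $n$ \cite{mo,ahw}. Hence $P$ splits.
\end{proof}

\begin{theorem}\label{split}
Let $2r>d$ and $c=\max(1,d-r)$. The following are equivalent: {\rm(i)} $P$ splits; {\rm(ii)} $e^\st(P)=0$; {\rm(iii)} $e_c(P)=0$.
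\end{theorem}

\begin{proof}
By (\ref{truncate}) we need only show that (ii) implies (i). If $r\leq2$, then $d\leq r+1$, and this follows from \cite{mu1,af1}. Let $r\geq3$.

Choose a section of $S^\st$, and let $\mathcal F$ be the fibre of $S\to S^\st$ over it, viewed as a sheaf of spaces on $X_\Nis$. By (\ref{section}) it suffices to find a global section of $\mathcal F$. Both $Y^\st$ and the fibre $F$ of (\ref{fibre}) are simply connected. So $\mathcal F$ is locally equivalent to $F$, and the sheaves $\pi_jF$ do not depend on base points. They therefore carry an action of $GL_r$, and the homotopy sheaves of $\mathcal F$ are the twists $(\pi_jF)(L)$. The Postnikov tower of $\mathcal F$ converges, and the obstructions to a section lie in
\[
H^{j+1}(X,(\pi_jF)(L)),\qquad 2r-3\leq j\leq d-1.
\]
As $d\leq2r-1$, only $j=2r-3$ and $j=d-1$ can occur.

For $j=d-1$ the group vanishes by (\ref{top}), since $\pi_jF$ is torsion. By (\ref{fibre})(2), the sheaf $\pi_{2r-3}F$ is associated to $U\mapsto[U_+,W]$, where $W=\Sigma^{3-2r}\Sigma^\infty F$ is torsion and lies in $\CC(2r,2r)$. Since $2r>d$, (\ref{vanish}) gives $[U_+,W]=0$ for all affine $U$ \'etale over $X$. Thus $\pi_{2r-3}F$ restricts to zero on $X_\Nis$, and so does its twist.
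\end{proof}

\begin{remark}
By \eqref{steps}, if $2r>d$ and $c_r(P)=0$, the remaining obstructions involve only the primes $\ell\leq d-r$. In corank two there is a single one, which lies in a quotient of $H^{2d-3,d-1}(X,\Z/2)$.
\end{remark}

\section{Applications I: corank two and Euler class groups}\label{two}
Let $W$ be a spectrum with $\pi_j(W)_*=0$ for $j<0$. The descent spectral sequence has an edge map, natural in $W$,
\[
\varepsilon_W:[\Th(-E),W]\longrightarrow H^r(X,\pi_0(W)_r(L)).
\]
It is injective if $H^{r+j}(X,\pi_j(W)_r(L))=0$ for all $j\geq1$. It is surjective if $H^{r+j+1}(X,\pi_j(W)_r(L))=0$ for all $j\geq1$. Here a unit $u$ acts through $\langle u\rangle\in\pi_0(\one)_0$, so $L$ and $L^\vee$ give the same twist. For $W=\one$ the target is $\CW^r(X,L^\vee)$, and $e^\st(P)$ maps to $e(P)$ (see \cite{bw}).

\begin{theorem}\label{chowwitt}
If $r\geq d-2$, then $\varepsilon_\one:\pi(P)\to\CW^r(X,L^\vee)$ is an isomorphism.
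\end{theorem}

\begin{proof}
Let $W=\one/f_2\one$, an extension of $H\Z$ by $\Sigma^{1,1}H\Z/2$. The $(r+j)$-fold contraction of $\pi_j(W)_r$ is $\pi_j(W)_{-j}$. Its value on a field $K$ lies in an exact sequence between
\[
H^{1-2j,\,1-j}(K,\Z/2)\qquad\text{and}\qquad H^{-2j,\,-j}(K,\Z).
\]
Both groups vanish for $j\geq1$. Hence $\varepsilon_W$ is injective on $\Ob_2(P)$. By (\ref{truncate}), $\pi(P)\simeq\Ob_2(P)$. Naturality of the edge map now shows that $\varepsilon_\one$ is injective.

For surjectivity the only group to consider is $H^d(X,\pi_1(\one)_r(L))$, with $d=r+2$. The sheaves $\pi_1(\one)_n$ are torsion for $n<0$ by (\ref{slices})(2). So this group vanishes by (\ref{top}).
\end{proof}

\begin{theorem}\label{coranktwo}
Let $d\geq3$ and $r=d-2$. Then $P$ splits if and only if $e(P)=0$.
\end{theorem}

\begin{proof}
The condition is necessary. Assume that $e(P)=0$. If $r=1$, then $c_1(P)=0$ and $P$ is free. In general $e^\st(P)=0$ by (\ref{chowwitt}). If $r\geq3$, then $2r>d$ and (\ref{split}) applies.

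There remains the case $r=2$, $d=4$. Here $Y\simeq SL_2$ and $QY$ are connected $H$-spaces, so their homotopy sheaves do not depend on base points. Put $M=\pi_2Y$ and $M^\st=\pi_2QY$. By (M3), the map $S\to S^\st$ is an equivalence on $1$-truncations. A section of $S^\st$ thus gives a section of $\tau_{\leq1}S$. The obstruction to lifting it to $\tau_{\leq2}S$ lies in the kernel of
\begin{equation}\label{inj}
H^3(X,M(L))\longrightarrow H^3(X,M^\st(L)).
\end{equation}
The only further obstruction lies in $H^4(X,(\pi_3Y)(L))$, which is zero by (\ref{fibre})(1) and (\ref{top}). By (\ref{section}) it suffices to prove that \eqref{inj} is injective.

The fibre sequences $Sp_{2n-2}\to Sp_{2n}\to\A^{2n}\setminus0$ give, as in \cite{af1}, an exact sequence
\[
\KMW_4\xrightarrow{\ \alpha\ }M\longrightarrow\pi_2Sp\longrightarrow0.
\]
The space $Sp$ is $\Omega^\infty$ of a shift of the hermitian $K$-theory spectrum \cite{pw}. So $Y\simeq Sp_2\to Sp$ factors through a map $QY\to Sp$ induced by a map of spectra. The resulting map $M^\st\to\pi_2Sp$ commutes with multiplication by $\langle u\rangle$. Therefore both maps in $M\to M^\st\to\pi_2Sp$ are $\Gm$-equivariant, and it is enough to show that $H^3(X,T(L))=0$, where $T$ is the image of $\alpha$.

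Let $a\in T_{-4}(k)$ correspond to $\alpha$. As in the proof of (\ref{top}), $u\cdot a-a$ lies in $T_{-5}(k)$, which is a quotient of $\KMW_{-1}(k)=\Z/2\cdot\eta$. So $u\cdot\alpha-\alpha$ is either zero or the composite of $\alpha$ with multiplication by $\eta[u]$. This multiplication has image in $\mathbf I^5$, which is zero on $X_\Nis$. Hence $T(L)\simeq T$ on $X_\Nis$.

By (\ref{fibre})(1), $m\alpha=0$ for some $m\geq1$. Let $T'$ be the kernel of $\KMW_4/m\to T$. We have $H^4(X,T')=0$ by (\ref{top}). So $H^3(X,T)$ is a quotient of $H^3(X,\KMW_4/m)=H^3(X,\KM_4/m)$. As $\dim X=4$, the latter group is a quotient of $H^{7,4}(X,\Z/m)$. By (\ref{suslin}) this is $H^7_{\text{\'et}}(X,\mu_m^{\otimes4})=0$.
\end{proof}

For $2n\geq d+3$, let $E^n(R)$ be the Euler class group of \cite{bs}. It is the obstruction group for lifting $n$ generators of $I/I^2$ to generators of $I$, where $I$ is an ideal of height $n$.

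\begin{corollary}\label{ecg}
If $2n\geq d+3$ and $n<d$, then $E^n(R)\simeq\Ob_{d-n}(R^n)$. In particular,
\[
E^{d-1}(R)\simeq CH^{d-1}(X)\quad(d\geq5),\qquad E^{d-2}(R)\simeq\CW^{d-2}(X)\quad(d\geq7).
\]
\end{corollary}

\begin{proof}
In this range Asok--Fasel \cite{af3} identify $E^n(R)$ with the cohomotopy group $[X,S^{2n,n}]$. By (\ref{freud}) the fibre of $S^{2n,n}\to QS^{2n,n}$ is $(2n-2)$-connected, so this group is $\pi(R^n)$. Apply (\ref{truncate}) and (\ref{chowwitt}).
\end{proof}

\section{Applications II: the range of the Chern and Euler criteria}
In this section $k$ is algebraically closed of any characteristic, $K=k(t)$, and $\ell$ is a prime, possibly equal to the characteristic.

\begin{definition}
A form $G\in k[t][x_0,\dots,x_n]$ of degree $\delta>0$ in the $x_i$ is \emph{$\ell$-admissible} if there are a power $q>1$ of $\ell$, integers $w_0,\dots,w_n$ pairwise distinct modulo $q$, and a form $G_0$ over $k$ in which every $x_i^\delta$ occurs, such that
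\[
G|_{t=s^q}=G_0(s^{w_0}x_0,\dots,s^{w_n}x_n).
\]
\end{definition}

For $\ell\neq\operatorname{char}k$ the next lemma can be deduced from \cite{elw}. We give a direct proof, modelled on the Lefschetz fixed point formula.

\begin{lemma}\label{chi}
Let $G$ be $\ell$-admissible. The Euler characteristic of every coherent sheaf on the hypersurface $\{G=0\}\subset\PP^n_K$ is divisible by $\ell$. Consequently the Euler characteristic on $\PP^n_K$ induces a homomorphism
\[
\chi:K_0(\PP^n_K\setminus\{G=0\})\longrightarrow\Z/\ell .
\]
\end{lemma}

\begin{proof}
Let $N$ be a finitely generated graded $K[x]/(G)$-module. With $s^q=t$, the field $K(s)$ is $\Z/q$-graded, and so is its discrete valuation ring $\Lambda=k[t]_{(t)}[s]$. Thus $N\otimes_KK(s)$ is graded by $\Z\times\Z/q$, and $y_i=s^{w_i}x_i$ has bidegree $(1,w_i)$. Let $N'$ be the $\Lambda[y]$-submodule generated by a finite set of homogeneous generators of $N$. Each $N'_\nu$ is a $\Lambda$-lattice in $N_\nu\otimes_KK(s)$. So $\overline N=N'/sN'$ is a finitely generated bigraded $k[y]$-module with $\dim_k\overline N_\nu=\dim_KN_\nu$, and it is killed by $G_0(y)$.

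Let $\zeta\in\mathbb C$ be a primitive $q$-th root of unity, and put
\[
H(z)=\sum_{\nu,w}(\dim_k\overline N_{\nu,w})\,\zeta^wz^\nu .
\]
Fix $i$. Since $y_i^\delta$ occurs in $G_0$, the module $\overline N$ is finite over $k[y_j:j\neq i]$. Hence $H(z)\prod_{j\neq i}(1-\zeta^{w_j}z)$ is a Laurent polynomial. This holds for each $i$, and the $\zeta^{w_j}$ are distinct. So $H(z)$ is itself a Laurent polynomial.

Apply the ring map $\Z[\zeta]\to\Z/\ell$, $\zeta\mapsto1$, to its coefficients. We find that $\ell$ divides $\dim_KN_\nu$ for all large $\nu$. By taking finite differences, $\ell$ divides the value of the Hilbert polynomial of $N$ at every integer. This proves the first assertion. The second follows from the localization sequence.
\end{proof}

\begin{theorem}\label{lines}
Let $r\geq2$. There are a smooth affine rational $k$-variety $X$ of dimension $r+\ell$ and a sum $P$ of $r$ line bundles on $X$ such that:
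\begin{enumerate}
\item $c_r(P)=0$, but $P$ does not split;
\item $e(P)=0$, if $\ell$ is odd and $\operatorname{char}k\neq2$;
\item $e_{\ell-1}(P)=0$, if $\operatorname{char}k=0$.
\end{enumerate}
If $r\geq3$ and one of $r,\ell$ is odd, we can take $\det P$ to be trivial.
\end{theorem}

\begin{proof}
Let $n=r+\ell-1$. Since $r\leq n+1\leq r\ell$, we can label the coordinates of $\PP^n$ as $x_{ij}$, with $0\leq i<r$ and $0\leq j<n_i$, where $1\leq n_i\leq\ell$. Put $t=\theta^\ell$ and $\lambda_i=\sum_j\theta^jx_{ij}$. Let $g_i\in k[t][x]$ be the norm of $\lambda_i$ for the extension $k[t]\subset k[\theta]$. Choose a power $D\geq r$ of $\ell$, and define
\[
G=\sum_{i=0}^{r-1}t^ig_i^D,\qquad X=\{G\neq0\}\subset\PP^n\times\Spec k[t^{\pm1}].
\]
Then $X$ is smooth, affine and rational of dimension $r+\ell$.

The form $g_i$ has degree $\ell$, and it is obtained from $g_i|_{t=1}$ by the substitution $x_{ij}\mapsto\theta^jx_{ij}$. Each $x_{ij}^\ell$ has coefficient $\pm1$ in $g_i|_{t=1}$. Setting $\theta=s^D$, we see that $G$ is $\ell$-admissible, with $q=\ell D$, $w_{ij}=i+jD$ and $G_0=G|_{t=1}$.

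Choose integers $a_2,\dots,a_r$ prime to $\ell$, and let $P$ be the restriction to $X$ of
\[
\OO(\ell)\oplus\OO(a_2)\oplus\cdots\oplus\OO(a_r).
\]
If $r\geq3$ and one of $r,\ell$ is odd, we can arrange that $\sum a_i=-\ell$, so that $\det P$ is trivial.

\smallskip
(1) Let $h$ be the hyperplane class. The subvariety $\lambda_0=\dots=\lambda_{r-1}=0$ of $\PP^n\times\Spec k[\theta^{\pm1}]$ has class $h^r$. Its push-forward to $\PP^n\times\Spec k[t^{\pm1}]$ has class $\ell h^r$ and is supported in $\{G=0\}$. So $c_r(P)=\ell a_2\cdots a_rh^r$ vanishes on $X$.

Suppose that $P$ splits. The Koszul complex of a unimodular element is exact, so $\lambda_{-1}(P^\vee)=\sum(-1)^i[\wedge^iP^\vee]$ is zero in $K_0(X_K)$, where $X_K=\PP^n_K\setminus\{G=0\}$. With $z=[\OO(-1)]$ we have
\[
\lambda_{-1}(P^\vee)=(1-z^\ell)(1-z)^{r-1}v(z),
\]
where $v\in\Z[z^{\pm1}]$ and $v(1)=a_2\cdots a_r$. Now $(1-z)^{r-1}$ is the class of a linear subspace $\PP^\ell$. Hence for every integer $j$,
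\[
\chi\big(z^{-j}(1-z^\ell)(1-z)^{r-1}\big)=\binom{j+\ell}{\ell}-\binom j\ell\equiv1\pmod\ell ,
\]
by Vandermonde's identity. So the map $\chi$ of (\ref{chi}) sends $\lambda_{-1}(P^\vee)$ to $a_2\cdots a_r\neq0$, a contradiction.

\smallskip
(2), (3) Let $J$ be one of the line bundle summands of $P$. Then $J^{\otimes q}$ is trivial on $X$, because $G$ has degree $q$. The $q$-th power map $\Th_X(J)\to\Th_X(J^{\otimes q})$ carries $e^\st(J)$ to $e^\st(J^{\otimes q})=0$. Locally on $X$ it is stably multiplication by $q$, so it becomes an equivalence after inverting $\ell$. Thus $e^\st(J)$ is killed by a power of $\ell$. Stable Euler classes are multiplicative, so the same is true of $e^\st(P)$, and of its images $e(P)$ and $e_{\ell-1}(P)$.

Both images map to $c_r(P)=0$ in $CH^r(X)$. The kernel of $\CW^r(X,\det P^\vee)\to CH^r(X)$ is killed by $2$, since $\mathbf I^{r+1}$ is. The kernel of $\Ob_{\ell-1}(P)\to CH^r(X)$ is killed by an integer prime to $\ell$, by \eqref{steps} and (\ref{slices})(1). This proves (2) and (3).
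\end{proof}

Taking $r>\ell$, we see that in corank $\ell$ the class $e_\ell(P)$ in (\ref{B}) cannot be replaced by $e_{\ell-1}(P)$. For even ranks there are also stably free examples in corank two.

\begin{theorem}\label{stablyfree}
Let $r\geq2$ be even and let $D>r$ be a power of $2$. Put
\[
G=\sum_{i=0}^rt^ix_i^D,\qquad R=k[t^{\pm1},x_0,\dots,x_r,G^{-1}],\qquad P=R^{r+1}/R\,(x_0,\dots,x_r).
\]
Then $\dim R=r+2$, and $P$ is stably free of rank $r$ and maps onto the complete intersection ideal $(x_1,\dots,x_r)$ of height $r$. But $P$ does not split.
\end{theorem}

\begin{proof}
The row $(x_0,\dots,x_r)$ is unimodular since $G$ is a unit. The surjection sends the standard generators of $P$ to $0,x_2,-x_1,\dots,x_r,-x_{r-1}$.

The form $G$ is $2$-admissible, with $q=D$ and $w_i=i$. Let $B=\PP^r_K\setminus\{G=0\}$, let $B'$ be the total space of $\OO(-1)$ over $B$, and let $\iota:B\to B'$ be the zero section. Then $B'\setminus B=\Spec(R\otimes_{k[t]}K)$, and there $P$ is the pull-back of $\mathcal E=\OO^{r+1}/\OO(-1)$.

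Suppose that $P$ has a unimodular element. The function $G$ on $B'$ vanishes exactly along $B$. After multiplication by a power of $G$, our element extends to a section of $\mathcal E$ over $B'$ whose zeros lie on $B$. Its Koszul complex $\mathcal K$ is exact outside $B$, and by d\'evissage it defines a class $\kappa\in K_0(B)$ with $\iota_*\kappa=\lambda_{-1}(\mathcal E^\vee)$. Using (\ref{chi}), put $\varphi(j)=\chi(\kappa\cdot[\OO(j)])\in\Z/2$.

Applying $\iota^*$ gives $(1-[\OO(1)])\kappa=\lambda_{-1}(\mathcal E^\vee)$. On $\PP^r_K$ the right side is the class of a rational point. Hence
\begin{equation}\label{parity}
\varphi(j)-\varphi(j+1)=1\qquad\text{for all }j.
\end{equation}

On the other hand, $\mathcal K^\vee\otimes\omega_{B'}$ is a shift of $\mathcal K\otimes\det\mathcal E\otimes\omega_{B'}$. Here $\det\mathcal E=\OO(1)$, and $\omega_{B'}$ is the pull-back of $\OO(-r)$. Duality for the closed immersion $\iota$ now gives
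\[
\kappa^\vee\cdot[\omega_B]=\pm\,\kappa\cdot[\OO(1-r)]\qquad\text{in }K_0(B).
\]
Lifting $\kappa$ to $K_0(\PP^r_K)$ and applying Serre duality, we get $\varphi(0)=\varphi(1-r)$. As $1-r$ is odd, this contradicts \eqref{parity}.
\end{proof}

\begin{proof}[Proof of (\ref{C}) and (\ref{D})]
For (\ref{C}), use (\ref{lines}) with $\ell=2$ if $r$ is odd, and (\ref{stablyfree}) if $r$ is even. In (\ref{D}), the positive assertions follow from \cite{mu1}, (\ref{murthy}) and (\ref{coranktwo}). The negative ones follow from (\ref{lines}), with $\ell=2$ for $d=r+2$ and with $\ell=3$ for $d=r+3$. For larger $d$, pull these modules back to $X\times\A^m$.
\end{proof}

\end{document}
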